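# A torus theorem for Galois groups with restricted ramification

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a number field, $p$ a prime, and $S$ any set of places of $K$ containing those above $p$ and $\infty$. We prove that every $p$-adic Lie subgroup of dimension at least $2$ of $G_{K,S}$ lies in the decomposition group of a place of $S$ prime to $p$. In particular $G_{K,S}$ does not contain $\mathbb Z_p^2$, as predicted by Leopoldt's conjecture. We deduce versions with restricted ramification of Geyer's theorem on abelian subgroups and of Neukirch's characterization of decomposition groups. They hold for finite $S$ and need no hypothesis on Tate–Shafarevich groups.

**Contents**

1. Tori and decomposition groups
2. The extension attached to a torus
3. Proof of the torus theorem
4. Further directions

---

Fix a prime $p$, a number field $K$, and a set $S$ of places of $K$ containing the archimedean places and the places above $p$. Write $K_S$ for the maximal extension of $K$ unramified outside $S$, and $G_{K,S}$ for its Galois group. When $S$ contains every place, the small closed subgroups of this group are well understood. Geyer [Ge] proved that the abelian ones are procyclic. Neukirch [Neu] proved that a subgroup isomorphic to the absolute Galois group of a local field lies in a decomposition group, and this is the first step of the Neukirch–Uchida theorem.

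Neukirch's argument rests on the local–global principle for $H^2$ with finite coefficients, which class groups obstruct when $S$ is finite. Ivanov [I1] studied this difficulty through the subgroups of the form $\mathbb Z_p\rtimes\mathbb Z_p$, which we call *tori*. The Sylow $p$-subgroups of the decomposition groups at the finite places of $S$ prime to $p$ have this form, and the problem is to decide whether there are any others. With two primes invertible, he showed that a non-abelian torus lies in a decomposition group exactly when, on an open subgroup, the action defining the semidirect product is cyclotomic. He could then recover the decomposition groups from $G_{K,S}$, assuming that all twisted Tate–Shafarevich groups with divisible coefficients are finite. Unconditional reconstruction results were obtained for large sets $S$: stable sets in [I2], and sets of non-zero density, among others, by Shimizu [Sh].

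Our aim is to solve this problem for every $K$, $S$ and $p$. In the analogy between number rings and $3$-manifolds, the answer says that $\operatorname{Spec}\mathcal O_{K,S}$ is atoroidal: every torus comes from the boundary.

**Theorem 1.** *Let $A$ be a closed subgroup of $G_{K,S}$ which is a $p$-adic Lie group of dimension at least $2$. Then $A$ has dimension $2$, and it fixes exactly one place of $K_S$ not dividing $p$. This place is finite and lies above $S$.*

*If $K$ contains $\mu_{2p}$, the same holds for the maximal pro-$p$ quotient of $G_{K,S}$ and the corresponding extension $K_S(p)$.*

Thus, if $S$ consists only of the places above $p$ and $\infty$, every $p$-adic Lie subgroup of $G_{K,S}$ has dimension at most $1$. In §3.5 we deduce the following form of Geyer's theorem.

**Theorem 2.** *The group $G_{K,S}$ has no closed subgroup isomorphic to $\mathbb Z_p^2$.*

*Suppose that $p$ is odd or that $K$ is totally imaginary. Let $B$ be a closed pro-$p$ subgroup of $G_{K,S}$ with a non-trivial abelian normal subgroup. Then $B$ is procyclic, or it lies in the decomposition group of a finite place above $S$ prime to $p$.*

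*Remark.* For totally imaginary $K$ and finite $S$, Leopoldt's conjecture for all finite subextensions of $K_S/K$ says that $G_{K,S}$ has strict cohomological $p$-dimension $2$ [NSW, §10.3]. This excludes $\mathbb Z_p^2$, whose strict cohomological dimension is $3$. To our knowledge, the first assertion of Theorem 2 was available for general $K$ and finite $S$ only under that conjecture.

We also obtain Neukirch's local theory.

**Theorem 3.** *The decomposition groups of the finite places of $K_S$ above $S$ and prime to $p$ are exactly the maximal elements among the closed subgroups of $G_{K,S}$ whose Sylow $p$-subgroups are $p$-adic Lie groups of dimension $2$. Every such subgroup lies in exactly one of them.*

*Consequently, if $S$ and $S'$ both contain the places above $\infty$ and above two given primes, any isomorphism $G_{K,S}\simeq G_{K',S'}$ maps the set of decomposition groups of the finite places above $S$ onto the corresponding set for $S'$.*

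The main point is to prove that the action in *every* torus $A$ is cyclotomic. Poitou–Tate duality attaches to $A$ an extension of Galois modules, which plays the role of the class dual to a surface in a $3$-manifold. Following Kropholler and Roller [KR], we restrict this class to $A$, where it measures how $A$ crosses its conjugates. Their splitting theorems do not carry over to pro-$p$ groups (see [CZ]), so the argument then takes another route. Suppose the action is not cyclotomic. If there is no crossing, we obtain a derivation with a bounded inverse, which cannot exist $p$-adically (§2.3). If there is a crossing, two conjugates of $A$ have open subgroups inside a common Lie group, which is too large to embed in a group of cohomological dimension $2$ (§3.3).

## 1. Tori and decomposition groups

This section collects the arithmetic that we need and treats the tori whose action is cyclotomic.

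All subgroups are closed, and "Lie group" means $p$-adic Lie group. A *compact module* is a profinite $\mathbb Z_p$-module with a continuous action. Tensor products of compact modules are completed. A map to $W[1/p]$ is a continuous map to $p^{-k}W$ for some $k$. We write $W(\psi)$ for the twist of $W$ by a character $\psi$.

### 1.1. Tori: definition and cohomology

A *torus* is a semidirect product $A=T\rtimes\langle\sigma\rangle$ of two copies of $\mathbb Z_p$ such that the character $\theta_A$, defined by
$$ata^{-1}=t^{\theta_A(a)}\qquad(a\in A,\ t\in T),$$
takes values in the torsion-free group $1+2p\mathbb Z_p$. This character is the determinant of the adjoint representation. It therefore depends only on $A$, and is compatible with passage to open subgroups.

Every compact Lie group of dimension $2$ has an open subgroup which is a torus. A subgroup of a torus is trivial, isomorphic to $\mathbb Z_p$, or open, and in the last case it is a torus. If $A$ is non-abelian, then $T=\ker\theta_A$, and the commutator subgroup of any open subgroup of $A$ is open in $T$.

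A torus is a Poincaré duality group of dimension $2$. For compact $A$-modules $W$ there are natural isomorphisms
$$H^i(A,W)\simeq H_{2-i}\bigl(A,W(\theta_A^{-1})\bigr).\tag{1.1}$$
In particular $H^2(A,\mathbb Q_p/\mathbb Z_p(\theta_A))\simeq\mathbb Q_p/\mathbb Z_p$.

### 1.2. Reminders on restricted ramification

Until §3.4 we assume that $K$ contains $\mu_{2p}$. Let $\Omega$ be $K_S$ or $K_S(p)$, and put $G=\operatorname{Gal}(\Omega/K)$. Every open subgroup of $G$ is a group of the same kind, attached to a finite extension of $K$. Let $\chi:G\to1+2p\mathbb Z_p$ be the cyclotomic character, and let $D_v$ be the decomposition group of a place $v$ of $\Omega$.

We use three standard facts [NSW, §§8.3 and 10.4].

- The groups $G$ and $G_{K,S}$ have the same cohomology with coefficients in discrete $p$-primary $G$-modules.
- We have $\operatorname{cd}_pG\le2$. Hence pro-$p$ subgroups of $G$ are torsion-free and, by [La], Lie subgroups of $G$ have dimension at most $2$.
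- The local invariants give an injection
$$H^2(G,\mu_{p^\infty})\hookrightarrow\bigoplus_{\mathfrak q\in S,\ \mathfrak q\nmid\infty}\mathbb Q_p/\mathbb Z_p.\tag{1.2}$$

Poitou–Tate duality will be used in the following form.

**Proposition 1.1.** *Suppose that $S$ is finite and $\Omega=K_S(p)$. Let $\mathcal V$ be the profinite set of finite places of $\Omega$ above $S$, and let $I$ be the kernel of the augmentation $\mathbb Z_p[[\mathcal V]]\to\mathbb Z_p$. For compact $G$-modules $W$ there is a natural isomorphism*
$$\operatorname{Hom}_G(I,W)\simeq H_2\bigl(G,W(\chi^{-1})\bigr).$$

*Proof.* Both sides commute with inverse limits, so we may take $W$ finite. The right side is then the Pontryagin dual of $H^2(G,W^\vee(\chi))$. By Poitou–Tate duality [Nek, §5.4], this dual is the compactly supported cohomology group $H^1_c(G_{K,S},W)$.

By definition, $H^1_c$ classifies $W$-torsors with Galois action, together with a point fixed by the local Galois group at each finite place of $S$. Equivalently, it classifies $G$-equivariant $W$-torsors $P$ with a continuous equivariant map $\mathcal V\to P$. Taking differences of points gives a homomorphism $I\to W$, and push-out gives the inverse construction. ∎

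### 1.3. Tori with cyclotomic action

The results of this subsection are essentially Ivanov's [I1, Lemma 2.3, Propositions 2.4 and 3.5]. We give proofs because we assume only one prime to be invertible, and because we also need the pro-$p$ case. Call a place of $\Omega$ *tame* if it is finite, lies above $S$, and does not divide $p$.

**Lemma 1.2.**

1. *If $v$ is tame, the Sylow $p$-subgroups of $D_v$ are non-abelian tori.*
2. *A torus in $G$ fixes at most one tame place.*
3. *If $v$ divides $p$, the Sylow $p$-subgroups of $D_v$ are not Lie groups.*

*Proof.* Let $v$ be tame and let $L/K$ be a finite subextension of $\Omega$. Let $\mathfrak q$ be the prime of $L$ below $v$, and let $\varpi$ generate a positive power of $\mathfrak q$. The Kummer tower $L(\mu_{p^\infty},\varpi^{1/p^\infty})$ lies in $\Omega$. Its ramification index and residue degree at $\mathfrak q$ are infinite, and it is unramified at every other prime not dividing $p$.

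A Sylow $p$-subgroup of the local absolute Galois group at $v$ is a non-abelian torus $\mathbb Z_p(1)\rtimes\mathbb Z_p$. Its image in the Galois group of the tower for $L=K$ has dimension $2$, so it injects into $G$. This proves (1).

Suppose that a torus $A$ fixes two tame places $v\ne v'$. Choose $L$ on which they differ, and shrink $A$ so that it fixes $L$. The commutator subgroup of $A$ is open in a Sylow subgroup of the inertia group of $v$, so it acts non-trivially on the tower attached to $v$. It also lies in the inertia group of $v'$, so it acts trivially on that tower. This proves (2).

Finally, $\Omega$ contains the compositum of the $\mathbb Z_p$-extensions of $\mathbb Q(\mu_{p^n})$, whose Galois group has rank tending to infinity with $n$. The field $\mathbb Q(\mu_{p^n})$ has one prime above $p$ and finite class number, so inertia at that prime is open in this Galois group. For $v\mid p$, a Sylow subgroup of $D_v$ therefore has Lie quotients of arbitrarily large dimension. This proves (3). ∎

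**Proposition 1.3.** *Let $A\subset G$ be a torus with $\theta_A=\chi|_A$. Then an open subgroup of $A$ fixes a tame place. In particular, $A$ is non-abelian.*

*Proof.* We have $H^2(A,\mu_{p^\infty})\ne0$. A non-zero class is the restriction of a class $\beta$ defined over a finite subextension $L$ of $\Omega^A/K$.

For each finite $L'/L$ in $\Omega^A$, the places of $L'$ at which $\beta$ has non-zero invariant form a finite set, which is non-empty by (1.2). These sets form an inverse system. Choose a point of the limit and extend it to a place $v$ of $\Omega$.

Restriction multiplies invariants by local degrees, so $p^\infty$ does not divide $[D_v:D_v\cap A]$. Thus $D_v\cap A$ is open in a Sylow $p$-subgroup of $D_v$, and this Sylow subgroup is a Lie group. By Lemma 1.2, $v$ is tame and $D_v\cap A$ is a non-abelian torus. It is therefore open in $A$. ∎

## 2. The extension attached to a torus

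From here to the end of §3.3, the set $S$ is finite and $\Omega=K_S(p)$. Then $G$ is a finitely generated pro-$p$ group.

In this section $A\subset G$ is a torus, $\theta=\theta_A$, and we suppose that the character
$$\alpha=\chi\theta^{-1}:A\to1+2p\mathbb Z_p$$
is **non-trivial**, hence of infinite order. Our goal is Proposition 2.3, which will force $A$ to meet some of its conjugates.

### 2.1. Measures on $G/A$

Put $X=G/A$, with base point $x_0$. For $x\in X$, let $A_x$ be its stabilizer, and set
$$\theta_x=\theta_{A_x},\qquad\alpha_x=\chi\theta_x^{-1},\qquad C_x=A\cap A_x.$$
Consider the compact induced module
$$M=\mathbb Z_p[[G]]\otimes_{\mathbb Z_p[[A]]}\mathbb Z_p(\alpha),\qquad m=1\otimes1.$$
A continuous section of $G\to X$ identifies $M$, as a $\mathbb Z_p$-module, with the module $\mathbb Z_p[[X]]$ of measures on $X$. Its Pontryagin dual becomes the module of locally constant functions $X\to\mathbb Q_p/\mathbb Z_p$, with a twisted action.

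For closed $Y\subset X$, let $M_Y$ be the submodule of measures supported on $Y$. The group $A_x$ acts on the line $M_{\{x\}}$ through $\alpha_x$. If $Y\setminus\{y\}$ is a disjoint union of sets $O$ that are open and closed in $Y$, then
$$M_Y/M_{\{y\}}=\prod_OM_O.\tag{2.1}$$

**Lemma 2.1.**

1. *Let $Y\subset X$ be closed and $A$-stable. Suppose that for every $x\notin Y$, either $C_x$ is trivial, or $C_x\simeq\mathbb Z_p$ and $\theta\theta_x\ne\chi$ on $C_x$. Then $H^1(A,M/M_Y)=0$.*
2. *We have $(M\otimes M)^A=0$.*

*Proof.* By (1.1), the Pontryagin dual of $H^1(A,M/M_Y)$ is $H^1(A,\mathcal F)$, where $\mathcal F=(M/M_Y)^\vee(\theta)$ consists of the locally constant functions vanishing on $Y$. The space $A\backslash X$ is profinite. A class is therefore zero as soon as it vanishes on some $A$-stable clopen neighbourhood of each orbit.

Take the direct limit of the cohomology groups over these neighbourhoods of an orbit $Ax$. It is zero if $x\in Y$. If $x\notin Y$, Shapiro's lemma identifies it with
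$$H^1\bigl(C_x,\mathbb Q_p/\mathbb Z_p(\theta\theta_x\chi^{-1})\bigr),$$
which vanishes by hypothesis. This proves (1).

For (2), apply the same argument on $X\times X$. The local term at $(x,x')$ is
$$H^2\bigl(C,\mathbb Q_p/\mathbb Z_p(\theta\alpha_x^{-1}\alpha_{x'}^{-1})\bigr),\qquad C=C_x\cap C_{x'}.$$
It vanishes if $C$ is not open in $A$. If $C$ is open, then $\alpha_x=\alpha_{x'}=\alpha$ on $C$, and the local term is dual to $\mathbb Z_p(\alpha^2)^C=0$. ∎

### 2.2. Construction of the extension

For a compact $G$-module $W$ and $w\in W^A$, let $D_w:M\to W\otimes M$ be the $G$-map sending $m$ to $w\otimes m$.

**Lemma 2.2.** *There is a non-zero $G$-map $\delta:I\to M$ with the following property. For every compact $G$-module $W$, every $G$-map $I\to W\otimes M$ equals $D_w\circ\delta$ for a unique $w\in W^A$.*

*Proof.* The module $(W\otimes M)(\chi^{-1})$ is induced from the $A$-module $W(\theta^{-1})$. Proposition 1.1, Shapiro's lemma and (1.1) give
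$$\operatorname{Hom}_G(I,W\otimes M)\simeq H_2\bigl(A,W(\theta^{-1})\bigr)\simeq W^A.$$
Let $\delta$ correspond to $1$ when $W=\mathbb Z_p$. The map $D_w$ is induced from the $A$-map $\mathbb Z_p(\alpha)\to W(\alpha)$ sending $1$ to $w$. By naturality, $D_w\circ\delta$ corresponds to $w$. ∎

Push out the sequence $0\to I\to\mathbb Z_p[[\mathcal V]]\to\mathbb Z_p\to0$ along $\delta$. We obtain an extension of compact $G$-modules
$$0\longrightarrow M\longrightarrow E\xrightarrow{\ \varepsilon\ }\mathbb Z_p\longrightarrow0.$$
Write $[v]\in E$ for the image of $v\in\mathcal V$. Then $\varepsilon([v])=1$ and $[v]-[v']=\delta(v-v')$.

### 2.3. The extension has no invariant line

**Proposition 2.3.** *There is no $e\in E$ such that $\varepsilon(e)=1$ and $ae-e\in\mathbb Z_pm$ for all $a\in A$.*

*Proof.* Suppose that such an $e$ exists. We construct a multiplication on the dual of $E$, and show that $m$ defines a derivation for it.

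*A fixed vector.* The tensor $e\otimes m-m\otimes e$ does not change when a multiple of $m$ is added to $e$. Hence $A$ acts on it through $\alpha$, and there is a $G$-map
$$\Psi:M\to E\otimes E,\qquad\Psi(m)=e\otimes m-m\otimes e.$$
Let $\Delta:I\to E\otimes E$ be the restriction of the map $v\mapsto[v]\otimes[v]$. We have
$$(1\otimes\varepsilon)(\Delta+\Psi\delta)=\delta-\delta=0,\qquad(\varepsilon\otimes1)(\Delta+\Psi\delta)=2\delta.$$
By the first equality, $\Delta+\Psi\delta$ takes values in $E\otimes M$. By Lemma 2.2 it equals $D_w\delta$ for some $w\in E^A$. The second equality gives $\varepsilon(w)=2$. Put $e_0=w/2\in E[1/p]$. This vector is fixed by $A$, and $\varepsilon(e_0)=1$.

*A comultiplication.* The map $\Delta=(D_w-\Psi)\delta$ takes values in symmetric tensors, and $\Psi$ takes values in antisymmetric ones. Symmetrizing gives $\Delta=\Sigma\delta$, where $\Sigma$ is the $G$-map sending $m$ to $e_0\otimes m+m\otimes e_0$. Since $E$ is a push-out, there is a $G$-map $\nabla:E\to(E\otimes E)[1/p]$ with
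$$\nabla[v]=[v]\otimes[v],\qquad\nabla m=e_0\otimes m+m\otimes e_0.\tag{2.2}$$
These formulas show that $(\varepsilon\otimes1)\nabla$ and $(1\otimes\varepsilon)\nabla$ are the identity. So $\nabla e_0-e_0\otimes e_0$ lies in $(M\otimes M)[1/p]$. It is fixed by $A$, and Lemma 2.1(2) gives
$$\nabla e_0=e_0\otimes e_0.\tag{2.3}$$

*The Leibniz rule.* For continuous linear forms $\lambda,\mu:E\to\mathbb Q_p$, put $\lambda*\mu=(\lambda\otimes\mu)\circ\nabla$. Define continuous functions on $G$ by $F_\lambda(g)=\lambda(ge_0)$ and $f_\lambda(g)=\lambda(gm)$. By (2.2) and (2.3),
$$F_{\lambda*\mu}=F_\lambda F_\mu,\qquad f_{\lambda*\mu}=F_\lambda f_\mu+f_\lambda F_\mu.$$
The vectors $ge_0-e_0$ lie in $p^{-1}M$, and $M$ is topologically spanned by the vectors $gm$. For the supremum norm on $G$ we therefore have
$$\|F_\lambda-F_\lambda(1)\|\le p\,\|f_\lambda\|.\tag{2.4}$$

If $G$ does not fix $e_0$, choose $\lambda$ with $F_\lambda(1)=0$ and $\|F_\lambda\|=1$. An $n$-fold product of $\lambda$ with itself has associated functions $F_\lambda^n$ and $nF_\lambda^{n-1}f_\lambda$. Then (2.4) gives $1\le p\,|n|_p\,\|f_\lambda\|$ for all $n\geq1$, which is false when $n$ is a large power of $p$.

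So $G$ fixes $e_0$, and $\nabla y=e_0\otimes y+y\otimes e_0$ for all $y\in M[1/p]$. Apply this to $y=[v]-e_0$. Formulas (2.2) and (2.3) give $y\otimes y=0$, so $[v]=e_0$ for every $v\in\mathcal V$. Hence $\delta=0$, a contradiction. ∎

## 3. Proof of the torus theorem

We keep the assumptions on $G$ made in §2. The next three subsections prove the following statement, from which the theorems of the introduction will follow.

**Theorem 3.1.** *Every torus $A\subset G$ satisfies $\theta_A=\chi|_A$.*

In proving it, we may replace $G$ by any open subgroup containing $A$.

### 3.1. Centralizers and normalizers

**Lemma 3.2.** *In a torsion-free pro-$p$ group with no subgroup isomorphic to $\mathbb Z_p^2$, the centralizer of every non-trivial element is procyclic.*

*Proof.* Let $Z$ be the centralizer of $z\ne1$. For $y\in Z$, the group $\langle y,z\rangle$ is abelian, hence isomorphic to $\mathbb Z_p$. So $Z/\langle z\rangle$ is a torsion profinite group, and it is locally finite by Zelmanov's theorem [Ze].

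A finitely generated subgroup of $Z$ containing $z$ thus has a centre of finite index. By Schur's theorem its commutator subgroup is finite, hence trivial. Therefore $Z$ is abelian. Being torsion-free and without $\mathbb Z_p^2$, it is procyclic. ∎

**Lemma 3.3.** *Let $H$ be a normal subgroup of $G$ containing no $\mathbb Z_p^2$, and suppose that $G/H$ is a Lie group. Let $A\subset G$ be a torus, and let $T\simeq\mathbb Z_p$ be a normal subgroup of $A$ contained in $H$. After replacing $G$ by an open subgroup containing $A$, we have*
$$T\cap gTg^{-1}=1\qquad\text{for all }g\in G\setminus A.\tag{3.1}$$

*Proof.* By Lemma 3.2, all non-trivial subgroups of $T$ have the same centralizer $Z\simeq\mathbb Z_p$ in $H$. Let $N$ be the normalizer of $Z$ in $G$. It contains every $g$ with $T\cap gTg^{-1}\ne1$, and in particular it contains $A$.

The map $N\to G/H\times\operatorname{Aut}(Z)$ has kernel $Z$, so $N$ is a Lie group. Its dimension is at most $2$, so $A$ is open in $N$. Now take an open subgroup of $G$ whose intersection with $N$ is $A$. ∎

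### 3.2. The abelian case

**Proposition 3.4.** *The group $G$ contains no $\mathbb Z_p^2$.*

*Proof.* By Proposition 1.3, $\chi$ is non-trivial on every abelian torus. So $H=\ker\chi$ contains no $\mathbb Z_p^2$.

Suppose that $A\subset G$ is an abelian torus. Then $\theta=1$ and $\alpha=\chi|_A\ne1$, so §2 applies. By Lemma 3.3 we may assume (3.1) for $T=A\cap H$. For $x\ne x_0$, this says that $\chi$ is injective on $C_x$. Since $\theta\theta_x=1$, Lemma 2.1(1) applies to $Y=\{x_0\}$ and gives $H^1(A,M/\mathbb Z_pm)=0$.

The extension $E/\mathbb Z_pm$ of $\mathbb Z_p$ by $M/\mathbb Z_pm$ therefore splits over $A$. This contradicts Proposition 2.3. ∎

From now on we know that non-trivial elements of $G$ have procyclic centralizers.

### 3.3. The non-abelian case

Suppose that $A$ is a non-abelian torus with $\alpha\ne1$, and put $T=\ker\theta$. The commutator subgroup of $A$ is open in $T$, so $\chi$ is trivial on $T$.

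By Lemma 3.3, applied with $H=G$, we may assume (3.1). For $x=gx_0\ne x_0$, the group $C_x$ is then trivial or isomorphic to $\mathbb Z_p$. Indeed, if it were open in $A$, its commutator subgroup would be a non-trivial subgroup of $T\cap gTg^{-1}$.

#### 3.3.1. The crossing locus

Define the $A$-stable set
$$Y=\{x_0\}\cup\{x\ne x_0:\ C_x\ne1\text{ and }\theta\theta_x=\chi\text{ on }C_x\}.$$
For $x=gx_0\in Y\setminus\{x_0\}$, **both $\theta$ and $\theta_x$ are injective on $C_x$**. If one of them were trivial on $C_x$, then so would be $\chi$, and hence so would be the other. The group $C_x$ would then lie in $T\cap gTg^{-1}$.

**Lemma 3.5.** *The set $Y$ is closed in $X$, and every $A$-orbit in $Y\setminus\{x_0\}$ is open in $Y$.*

*Proof.* We first show that all the non-trivial groups $C_x$ meet a fixed compact set $Q\subset G\setminus\{1\}$.

The $p$-th powers form a neighbourhood of $1$ in $A$. Choose an open normal subgroup $U$ of $G$ such that every element of $A\cap U$ is a $p$-th power in $A$, and let $p^k$ be the exponent of $G/U$. Put
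$$Q=\{a^{p^k}:a\in G\setminus U\}.$$
This set is compact, and it does not contain $1$ because $G$ is torsion-free.

Let $x\ne x_0$ with $C_x\ne1$, and let $Z\simeq\mathbb Z_p$ be the centralizer of $C_x$. A generator $a$ of $Z\cap A$ is not a $p$-th power in $A$, since any root of $a$ lies in $Z$. So $a\notin U$, and $a$ is not a $p^k$-th power in $Z$. It follows that $Z^{p^k}\subset A$. In the same way $Z^{p^k}\subset A_x$. Hence $a^{p^k}\in C_x\cap Q$.

Now let $y_n\in Y$ converge to a point $y\ne x_0$ of the metrizable space $X$. Write $y_n=g_ny$ with $g_n\to1$. After passing to a subsequence, there are $c_n\in C_{y_n}\cap Q$ converging to some $c\ne1$. In the limit, $c\in C_y$ and $\theta(c)\theta_y(c)=\chi(c)$. These characters have torsion-free values, so the identity holds on all of $C_y\simeq\mathbb Z_p$. Thus $y\in Y$, and $Y$ is closed.

It remains to show that $y_n\in Ay$ for large $n$ in this subsequence. Since $\theta(c)\ne1$, we can raise $c_n$ to $p$-adic exponents tending to $1$ and arrange that $\theta(c_n)=\theta(c)$. Then $c_n\in Tc$, so $\chi(c_n)=\chi(c)$. The definition of $Y$ now gives
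$$\theta_y(g_n^{-1}c_ng_n)=\theta_{y_n}(c_n)=\theta_y(c).$$

The map $t\mapsto tct^{-1}=t^{1-\theta(c)}c$ is a homeomorphism from $T$ onto an open subset of $Tc$. The same holds in $A_y$, because $\theta_y(c)\ne1$. For large $n$ we can therefore write
$$c_n=t_nct_n^{-1},\qquad g_n^{-1}c_ng_n=s_ncs_n^{-1},$$
with $t_n\in A$ and $s_n\in A_y$ tending to $1$.

The elements $t_n^{-1}g_ns_n$ centralize $c$ and tend to $1$. Since $\langle c\rangle$ is open in its centralizer, they eventually lie in $\langle c\rangle\subset A$. Then $g_n\in AA_y$, that is, $y_n\in Ay$. ∎

By Lemma 2.1(1), $H^1(A,M/M_Y)=0$. So there is $e\in E$ with $\varepsilon(e)=1$ such that the cocycle
$$z(a)=ae-e\qquad(a\in A)$$
takes values in $M_Y$. By Lemma 3.5, it has a component $z_O$ with values in $M_O$ for each orbit $O\subset Y\setminus\{x_0\}$.

If every $z_O$ were a coboundary, (2.1) would allow us to change $e$ so that $z$ takes values in $\mathbb Z_pm$. Proposition 2.3 forbids this. We fix an orbit $O$ for which $z_O$ is not a coboundary, a point $y=gx_0\in O$, and a generator $c$ of $C=C_y$.

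#### 3.3.2. Restriction to the intersection

The next computation is the one behind Mazur's Bernoulli measure and the pole of the $p$-adic zeta function.

**Lemma 3.6.** *There is a free $C$-orbit $O'$, open in $O$, such that the component of $z(c)$ in $M_{O'}$ does not lie in $(c-1)M_{O'}$.*

*Proof.* By (1.1) and Shapiro's lemma,
$$H^1(A,M_O)\simeq H_1\bigl(C,\mathbb Z_p(\alpha_y\theta^{-1})\bigr)=H_1(C,\mathbb Z_p)\simeq\mathbb Z_p.$$
So the class of $z_O$ has infinite order. The subgroup $A'=TC$ is open in $A$, and $O_1=A'y=Ty$ is open and closed in $O$. By Shapiro's lemma again, the component $z_1$ of $z|_{A'}$ in $M_{O_1}$ has infinite order in $H^1(A',M_{O_1})$.

Let $\tau$ generate $T$, and put $q=\theta(c)=\alpha_y(c)\ne1$. The map $b\mapsto\tau^by$ identifies $\mathbb Z_p$ with $O_1$, and $c$ acts on it by multiplication by $q$. Every $C$-orbit in $O_1$ other than $\{y\}$ is therefore free and open. We identify $M_{O_1}$ with $\mathbb Z_p[[u]]$ so that
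$$\tau f(u)=(1+u)f(u),\qquad cf(u)=q\,f\bigl((1+u)^q-1\bigr).$$
The line $M_{\{y\}}$ consists of the constants.

Suppose that none of these free orbits has the required property. By (2.1), we can change $z_1$ by a coboundary so that $z_1(c)$ is constant. Since $c$ acts on constants by $q\ne1$, after inverting $p$ we can arrange that $z_1(c)=0$. The relation $c\tau=\tau^qc$ then gives
$$c\,z_1(\tau)=\frac{(1+u)^q-1}{u}\,z_1(\tau).$$
So the Laurent series $h=z_1(\tau)/u$ satisfies $q\,h((1+u)^q-1)=h(u)$.

Expand $h=\sum_{n\ge-1}h_n\log(1+u)^n$ in $\mathbb Q_p((u))$. The equation reads $q^{n+1}h_n=h_n$, so only $h_{-1}$ can be non-zero. Thus
$$z_1(\tau)\log(1+u)=h_{-1}u.$$
Both factors on the left converge on the open unit disc. Evaluating at $u=\zeta-1$, with $\zeta$ a primitive $p$-th root of unity, gives $h_{-1}=0$. Hence $z_1(\tau)=0$ and $z_1=0$. This contradicts the fact that its class has infinite order. ∎

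#### 3.3.3. A Lie group of dimension too large

We now compute the same restriction to $C$ from the second torus $A_y$, whose crossing locus is $gY$.

**Lemma 3.7.** *We have $O'\subset gY$.*

*Proof.* The set $gY$ is stable under $A_y$, hence under $C$. If the lemma is false, then $O'$ is disjoint from the closed $C$-stable set $R=(Y\setminus O')\cup gY$.

By Lemma 3.6, some continuous $C$-invariant form $M_{O'}\to\mathbb Q_p/\mathbb Z_p$ is non-zero on the component of $z(c)$. View it as a locally constant function on $O'$ and extend it to $X$. The extension is invariant for the twisted action on a small $C$-stable clopen neighbourhood of $O'$, which we take disjoint from $R$. Replacing it by zero outside this neighbourhood gives a $C$-invariant form $\phi:M\to\mathbb Q_p/\mathbb Z_p$ that kills $M_R$. By construction, $\phi(ce-e)\ne0$.

On the other hand,
$$ce-e=\bigl(c(ge)-ge\bigr)-(c-1)(ge-e).$$
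The first term equals $g\,z(g^{-1}cg)$, which lies in $M_{gY}$. The second lies in $(c-1)M$. The form $\phi$ kills both, a contradiction. ∎

Choose $w\in O'$. Then $w\in gY\setminus\{y\}$, so $A_y\cap A_w\simeq\mathbb Z_p$. This group meets $C$ trivially, because $O'$ is a free orbit. The Lie algebras of $C$ and $A_y\cap A_w$ therefore span that of $A_y$, and $O'=Cw$ is open in $A_yw$. It is also open in $Aw=O$.

Let $B$ be the stabilizer in $G$ of the compact set $O'$. By the preceding paragraph, $B$ contains an open subgroup of $A$ and an open subgroup of $A_y$. Since $C$ acts transitively on $O'$, we have
$$B=C\cdot(B\cap A_w).$$
So $B$ is a product of at most three procyclic subgroups. A pro-$p$ group that is a product of finitely many procyclic subgroups has finite rank [DDMS, Theorem 3.17], and is therefore a Lie group.

As a Lie subgroup of $G$, the group $B$ has dimension at most $2$. Hence $B\cap A$ and $B\cap A_y$ are both open in $B$, and $C=A\cap A_y$ has dimension $2$. This is absurd, and Theorem 3.1 is proved. ∎

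### 3.4. Passage to the full Galois group

We now prove Theorem 1. Let $S$ be arbitrary, and let $\mathcal G$ be $G_{K,S}$ or, when $\mu_{2p}\subset K$, its maximal pro-$p$ quotient. Let $A\subset\mathcal G$ be a Lie subgroup of dimension at least $2$. The open subgroup of $\mathcal G$ fixing $\mu_{2p}$ has cohomological $p$-dimension at most $2$. So $A$ has dimension $2$, and it contains an open torus $A_0$ fixing $\mu_{2p}$.

Consider the maps
$$A_0\longrightarrow\operatorname{Gal}(L_{S_1}(p)/L).$$
Here $L$ runs over the finite extensions of $K(\mu_{2p})$ fixed by $A_0$, and $S_1$ runs over the finite sets of places of $L$ above $S$ that contain the places above $p$ and $\infty$.

The kernels form a filtered family with trivial intersection. Indeed, given $a\ne1$ in $A_0$, choose an open normal subgroup $V$ of $\mathcal G$ that fixes $\mu_{2p}$ and does not contain $a$. Then $a$ survives in $A_0V/V$, which is the Galois group of a finite $p$-extension of such a field $L$.

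Choose a kernel $J$ of minimal dimension. Any smaller kernel $J'$ has finite index in $J$. Since $A_0/J'$ is torsion-free, $J'=J$. Hence $J=1$, and one of these maps is injective. It respects $\chi$ and $\theta$, so Theorem 3.1 gives $\theta_{A_0}=\chi|_{A_0}$.

By Proposition 1.3, an open subgroup of $A$ fixes a tame place $v$. By Lemma 1.2(2), no other tame place is fixed by an open subgroup of $A$. For $a\in A$, the place $av$ has this same property, so $av=v$. Finally, the decomposition groups of archimedean places and of places outside $S$ are procyclic, so they cannot contain $A$. This proves Theorem 1. ∎

### 3.5. The theorems of Geyer and Neukirch

*Proof of Theorem 2.* By Theorem 1 and Lemma 1.2(1), every two-dimensional Lie subgroup of $G_{K,S}$ contains a non-abelian torus. This excludes $\mathbb Z_p^2$.

Under the additional hypothesis, $\operatorname{cd}_pG_{K,S}\le2$, so $B$ is torsion-free. A non-trivial abelian normal subgroup $C$ of $B$ is then isomorphic to $\mathbb Z_p$. Its centralizer $Z$ in $B$ is procyclic by Lemma 3.2, and $B/Z$ embeds in $\mathbb Z_p^\times$. So $B$ is a Lie group of dimension $1$ or $2$. In dimension $1$, a torsion-free pro-$p$ Lie group is procyclic. In dimension $2$, Theorem 1 applies. ∎

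*Proof of Theorem 3.* Let $B\subset G_{K,S}$ have a Sylow $p$-subgroup $A$ that is a Lie group of dimension $2$. Let $v$ be the tame place fixed by $A$, and let $b\in B$.

For any open normal subgroup $U$ of $G_{K,S}$, the groups $A\cap U$ and $bAb^{-1}\cap U$ are Sylow subgroups of $B\cap U$. They are therefore conjugate under $U$. Their fixed tame places are $v$ and $bv$, so $bv\in Uv$. As $U$ is arbitrary, $bv=v$.

Thus $B\subset D_v$, and $v$ is the only tame place with this property. Each $D_v$ is itself such a group $B$, by Lemma 1.2(1). This proves the first part. For the second, every finite place is prime to at least one of the two given primes, and we apply the first part to each of them. ∎

## 4. Further directions

**Demushkin subgroups of higher rank.** Tori are Demushkin groups of rank $2$. One may ask whether every Demushkin subgroup of $G_{K,S}(p)$ lies in a decomposition group. Our method does not decide this, because §3.3 uses the fact that tori are Lie groups. The analogy with $3$-manifolds gives no reason to expect a positive answer, since hyperbolic manifolds contain many immersed surfaces.

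**Sets $S$ that omit places above $p$.** We used the places above $p$ for the bound on cohomological dimension, for Proposition 1.1, and to have the cyclotomic character defined on $G$. We prove nothing about Lie subgroups of tamely ramified or unramified Galois groups.

**Leopoldt's conjecture.** For totally imaginary $K$, this conjecture predicts that $H_2(B,\mathbb Z_p)=0$ for every subgroup $B$ of $G_{K,S}$. Theorem 1 proves the prediction when $B$ is a Lie group, since a non-abelian torus has $H_2(A,\mathbb Z_p)=0$. The conjecture itself is the case of open subgroups, which these arguments do not reach.
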